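# Levenshtein's bound for difference systems of sets is asymptotically tight for every alphabet size and every index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r_q(v,\rho)$ be the least redundancy of a $q$-ary difference system of sets of index $\rho$ over $\mathbb Z_v$. We prove that $r_q(v,\rho)\sim\sqrt{q\rho v/(q-1)}$ as $v\to\infty$ through all integers. For any fixed $\delta>0$, this holds uniformly for $q\ge2$ and $1\le\rho\le(1-\delta)(1-1/q)v$. In particular it holds for every fixed $q$ and $\rho$, which solves the asymptotic problem posed by Fujiwara and Tonchev. As a consequence, the smallest difference basis of $\mathbb Z_v$ has size $(1+o(1))\sqrt v$, which settles a problem stated by Banakh and Gavrylkiv.

## 1. Introduction

A *difference system of sets* (DSS) of index $\rho$ over $\mathbb Z_v$ is a family of disjoint sets $Q_1,\dots,Q_q\subseteq\mathbb Z_v$ such that every nonzero element has at least $\rho$ representations $a-b$ with $a,b$ in different sets. Its *redundancy* is $r=\sum|Q_i|$, and $r_q(v,\rho)$ denotes the least possible redundancy. We allow empty sets. This is immaterial when $r\ge q$, since splitting a set cannot decrease the index. Writing the symbol $i$ in the positions $Q_i$ gives a self-synchronizing code with comma-free index $\rho$ and $v-r$ free positions.

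Put
$$\kappa=\kappa(q,\rho)=\sqrt{\frac{q\rho}{q-1}}.$$
Counting pairs gives
$$\rho(v-1)\le r^2-\sum_i|Q_i|^2=\Big(1-\frac1q\Big)r^2-\sum_i\Big(|Q_i|-\frac rq\Big)^2, \tag{1}$$
and hence Levenshtein's bound $r_q(v,\rho)\ge\kappa\sqrt{v-1}$ [6].

### Previous results

- Levenshtein [6] proved that the bound is asymptotically tight when $q=2$ and $\rho=o(v)$ (see [9, Theorem I.2]).
- Fujiwara and Tonchev [3] gave product constructions of asymptotically optimal DSSs with low redundancy rate $r/v$. These require special composite lengths and enlarge the alphabet. They named the determination of $r_q(v,\rho)$ or its asymptotics, for small $q$ and $\rho\ge3$, as the most important open problem.
- Tsunoda and Fujiwara [9] proved asymptotic tightness for fixed $q$ and $\rho=\lceil\delta v\rceil$, where $0<\delta<1-1/q$ is constant. Their construction is uniformly random, and does not apply to bounded $\rho$.

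These results leave open the highest-rate regime, in which $q\ge3$ and $\rho$ is fixed or grows slowly.

This regime contains another known problem. Let $\gamma_g(\mathbb Z_v)$ be the least size of a set in which every element of $\mathbb Z_v$ occurs at least $g$ times as a difference. Clearly $\gamma_g(\mathbb Z_v)\ge\sqrt{gv}$. Building on work of Rédei–Rényi, Leech and Golay, Banakh and Gavrylkiv [1] showed that
$$\limsup_{v\to\infty}\gamma_1(\mathbb Z_v)/\sqrt v\le 64/\sqrt{3083}=1.1526\ldots,$$
and stated as an open problem whether the limit is $1$. Kravitz [4] proved that $\liminf_v\gamma_g(\mathbb Z_v)/\sqrt{gv}=1+O(g^{-c})$ for a constant $c>0$. He also showed that random sets are asymptotically optimal when $g/\log v\to\infty$.

### New results

**Theorem 1.** *For every $\varepsilon\in(0,1]$ there is a $v_0$ with the following property. If $v\ge v_0$, $q\ge2$ and $\rho\ge1$ are integers, then*
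$$r_q(v,\rho)\le(1+\varepsilon)\sqrt{\frac{q\rho v}{q-1}},$$
*provided that the right-hand side is at most $v$.*

The threshold $v_0$ depends only on $\varepsilon$, and there is no arithmetic condition on $v$. The theorem contains the asymptotic formulas of [6] and [9]. For fixed $q$ and $\rho=o(v)$, the systems can also be taken regular, as in [3]. Indeed, (1) forces $|Q_i|=(1+o(1))r/q$, so adding $o(r)$ points equalizes the sizes.

**Corollary 2.** *As $v\to\infty$, we have $\gamma_g(\mathbb Z_v)=(1+o(1))\sqrt{gv}$, uniformly for $1\le g\le v$. In particular $\gamma_1(\mathbb Z_v)/\sqrt v\to1$.*

*Proof.* Choose $q$ with $\sqrt{q/(q-1)}\le1+\varepsilon$ and put $\rho=g$. If the proviso of Theorem 1 holds, take the union of the sets of the DSS. Otherwise take all of $\mathbb Z_v$. In both cases $\gamma_g(\mathbb Z_v)\le(1+\varepsilon)^2\sqrt{gv}$. ∎

The results are asymptotic, and we do not estimate $v_0$.

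### Outline

Section 2 solves a version of the problem in a conveniently chosen finite abelian group. Section 3 moves this solution to a real torus, where it becomes a covering by open sets. Such a covering survives a small perturbation of the period lattice. Section 4 uses this to pass to every large cyclic group. Section 5 proves uniformity in $q$ and $\rho$.

The main difficulty is to control carries without losing a constant factor. We arrange blocks of coordinates in a cycle. Each block carries a label from a Singer difference set, and this label sets a slope in the next block. The carry in one block is then a function of the carry in the preceding block. For most target differences one of these functions is constant, so the carries can be chosen consistently around the cycle.

Lifting Singer sets with a carry of $0$ or $1$ goes back to Rédei and Rényi (see [1]). The coalescence argument is inspired by coupling from the past [7] and by the use of cycles in random layered digraphs in [2].

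**Conventions.** Write $[q]=\{1,\dots,q\}$. A *coloured list* is a finite indexed family, with repetitions allowed, in which each entry has a colour from $[q]$. An ordered pair of entries is *mixed* if the colours differ. Distances are in the sup norm, $\mathbf e_i$ denotes a standard basis vector, and $\{x\}$ is the fractional part of a real number $x$. In Sections 2–4, $q$ and $\rho$ are fixed.

## 2. Lists in an auxiliary group

**Lemma 3.** *Let $p\to\infty$ through primes, and let $K=\mathbb F_p^{2q+1}$. There are a coloured index set $\Omega$ with $|\Omega|=(\kappa+o(1))\sqrt{|K|}$ and maps $\alpha,\beta:\Omega\to K$ such that every element of $K$ equals $\alpha(\omega)-\beta(\omega')$ for at least $\rho$ mixed pairs $(\omega,\omega')$.*

*Proof.* Write $K=\mathbb F_p\times\mathbb F_p^q\times\mathbb F_p^{q-1}\times\mathbb F_p$, and make the following choices.

- Partition $\mathbb F_p$ into sets $I_1,\dots,I_q$ of size $p/q+O(1)$.
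- Put $m=\lceil\rho p/(q-1)\rceil$. For each $c\in[q]$, choose $b_c:[q]\times[m]\to\mathbb F_p$ whose restriction to $([q]\setminus\{c\})\times[m]$ takes every value at least $\rho$ times. Let $b=(b_1,\dots,b_q)$.
- Put $a=\lceil\kappa\sqrt p\rceil$, $U=\{0,\dots,a-1\}$ and $U'=\{-ja:0\le j<\lceil p/a\rceil\}$. Then $U-U'=\mathbb F_p$.

For $c\in[q]$, let
$$X_c=I_c\times\{z\in\mathbb F_p^q:z_c=0\}\times\{0\}\times U.$$
Let $Y_c$ be the list of the elements
$$(0,\,b(c,s),\,w,\,u'),\qquad s\in[m],\ w\in\mathbb F_p^{q-1},\ u'\in U'.$$
Since $\rho/((q-1)\kappa)=\kappa/q$, both $X_c$ and $Y_c$ have length $(\kappa/q+o(1))p^{q+1/2}$.

Let $(g_0,g,g',g'')\in K$, and choose $c$ with $g_0\in I_c$. At least $\rho$ pairs $(c',s)$ with $c'\ne c$ satisfy $b_c(c',s)=-g_c$. For each of them, take $z=g+b(c',s)$, $w=-g'$, and $u\in U$, $u'\in U'$ with $u-u'=g''$. Then $z_c=0$, so we have represented the given element as an entry of $X_c$ minus an entry of $Y_{c'}$.

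Pad all $2q$ lists with arbitrary elements to their maximum length $l$. Take $\Omega=[q]\times[l]$, coloured by the first coordinate. Let $\alpha(c,\cdot)$ enumerate $X_c$, and let $\beta(c,\cdot)$ enumerate $Y_c$. ∎

We next replace the two lists by many lists, any two of which work together.

**Lemma 4.** *For every $N\ge2$ and $\eta>0$ there are a finite abelian group $H$ and coloured lists $D_1,\dots,D_N$ in $H$, each of length at most $(\kappa+\eta)\sqrt{|H|}$, with the following property. For all $i\ne j$, every element of $H$ is the difference of at least $\rho$ mixed pairs in $D_i\times D_j$.*

*Proof.* Apply Lemma 3 with a large prime $p>N$. Let $\mathcal P_m$ be the space of polynomials of degree at most $m$ in $\mathbb F_p[T]$. Put
$$H=\operatorname{Hom}_{\mathbb F_p}(\mathcal P_{2N},K),\qquad |H|=|K|^{2N+1}.$$
For $i\in[N]$, let $f_i=(T-i)^N$, and let $W_i\le H$ consist of the maps vanishing on $f_i\mathcal P_N$. Then $|W_i|=|K|^N$. For $i\ne j$, the polynomials $f_i,f_j$ are coprime, so $f_i\mathcal P_N\cap f_j\mathcal P_N=\mathbb F_pf_if_j$. Taking annihilators gives
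$$W_i+W_j=\{\psi\in H:\psi(f_if_j)=0\}. \tag{2}$$

The polynomials $f_1,\dots,f_N$ are linearly independent, by the Vandermonde determinant and the fact that no $\binom Nm$ vanishes modulo $p$. Hence, for fixed $i$, so are the products $f_if_j$ with $j\ne i$. For each $\omega\in\Omega$ we may therefore choose $\psi_{i,\omega}\in H$ with
$$\psi_{i,\omega}(f_if_j)=\begin{cases}\alpha(\omega)&\text{if }j>i,\\ \beta(\omega)&\text{if }j<i.\end{cases}$$
Let $D_i$ list the elements $\psi_{i,\omega}+w$ for $\omega\in\Omega$ and $w\in W_i$, each with the colour of $\omega$. Its length is $|\Omega||K|^N=(\kappa+o(1))\sqrt{|H|}$.

Let $i<j$ and $\psi\in H$. At least $\rho$ mixed pairs satisfy $\alpha(\omega)-\beta(\omega')=\psi(f_if_j)$. For each of them, (2) gives $\psi-\psi_{i,\omega}+\psi_{j,\omega'}=w-w'$ for some $w\in W_i$ and $w'\in W_j$. These are the required representations. For $i>j$, apply this to $-\psi$. ∎

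## 3. An optimal covering of a torus

Let $d=2k$, and let $\Gamma=h_1\mathbb Z\times\dots\times h_d\mathbb Z$ with positive integers $h_i$. The torus $\mathbb R^d/\Gamma$ has volume $V=h_1\cdots h_d$.

A *patch* is a triple $\pi=(a,L,P)$, where $a\in\mathbb R^d$, $L$ is an integer $d\times k$ matrix of rank $k$, and $P\subset\mathbb R^k$ is a bounded open box. We think of it as the parametrized set $a+LP$. It is *small* if $LP$ has diameter at most $1/2$.

Patches $\pi=(a,L,P)$ and $\pi'=(a',L',P')$ are *complementary* if $\det(L\,|\,L')=\pm1$. In that case
$$\pi-\pi':=a-a'+LP-L'P'$$
is an open subset of $\mathbb R^d$.

The *cost* of a coloured list of patches is $V^{-1/2}\sum\operatorname{vol}(P)$. Its *covering function* $F(x)$ is the number of triples $(\pi,\pi',\gamma)$ such that $(\pi,\pi')$ is a mixed complementary pair, $\gamma\in\Gamma$, and $x+\gamma\in\pi-\pi'$. This is a function on the torus, and the set where $F\ge\rho$ is open.

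**Proposition 5.** *For every $\eta>0$ there are a torus as above and a coloured list of patches, of cost at most $\kappa+\eta$, such that $F\ge\rho$ outside a set of volume at most $\eta V$.*

*Proof.*

**Step 1: ingredients.** Singer's theorem [8] states that if $N-1$ is prime and $h=N^2-N+1$, then there is an $N$-element set $S\subseteq\{0,\dots,h-1\}$ such that every nonzero residue modulo $h$ is uniquely a difference of two elements of $S$.

Choose $R\ge2$ with $2^{-R}\le\eta/2$. Then choose such an $N$ so large that
$$2R/h\le\eta/2,\qquad (N/\sqrt h)^R(\kappa+\eta/2)\le\kappa+\eta. \tag{3}$$
Take $H$ and the lists of Lemma 4 with parameter $\eta/2$, and index the lists as $D_i$ with $i\in S$.

We also need integer $e\times e$ matrices $M_i$, for $i\in S$, such that
$$\det(M_i-M_j)=\pm1\qquad(i\ne j). \tag{4}$$
These come from the standard cyclotomic example of an exceptional sequence (cf. [5]). Let $\ell\ge N$ be prime, let $\zeta$ be a primitive $\ell$-th root of unity, and put $e=\ell-1$. The elements $(\zeta^a-1)/(\zeta-1)$, for $0\le a<\ell$, lie in $\mathbb Z[\zeta]\cong\mathbb Z^e$. Their pairwise differences $\zeta^b(\zeta^{a-b}-1)/(\zeta-1)$ are units, because $\zeta$ and $\zeta^{a-b}$ are powers of each other. Thus the multiplication matrices of any $N$ of these elements satisfy (4).

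Take $\ell$ so large that $H$ is a product of $e$ cyclic groups, some possibly trivial. Identify $H$ with $\mathbb Z^e/\Gamma_*$ for a diagonal lattice $\Gamma_*$. For each list entry $\omega$, fix a lift $\tilde\omega\in\mathbb Z^e$ of its value.

**Step 2: the patches.** The torus has coordinate blocks $(y_t,z_t)\in\mathbb R^e\times\mathbb R^e$ for $t\in\mathbb Z_R\cup\{*\}$. The periods are as follows:

- each $z_t$ is taken modulo $\mathbb Z^e$;
- for $t\in\mathbb Z_R$, the vector $y_t$ is taken modulo $h\mathbb Z\times\mathbb Z^{e-1}$;
- $y_*$ is taken modulo $\Gamma_*$.

Thus $k=e(R+1)$ and $V=h^R|H|$.

For each word $\mathbf i=(i_t)\in S^{\mathbb Z_R}$ and each entry $\omega$ of $D_{i_0}$, define a patch $\pi(\mathbf i,\omega)$ with the colour of $\omega$. Its parameters are $u_t\in(0,1)^e$ for $t\in\mathbb Z_R\cup\{*\}$, and its blocks are
$$\big(i_t\mathbf e_1+u_t,\ M_{i_{t-1}}u_t\big)\quad(t\in\mathbb Z_R),\qquad\big(\tilde\omega+u_*,\ M_{i_0}u_*\big). \tag{5}$$
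Each parameter box has volume $1$, and there are at most $N^R(\kappa+\eta/2)\sqrt{|H|}$ patches. By (3), the cost is at most $\kappa+\eta$.

If $i_t\ne j_t$ for all $t\in\mathbb Z_R$, then $\pi(\mathbf i,\omega)$ and $\pi(\mathbf j,\omega')$ are complementary. Indeed, up to sign the determinant is a product of factors
$$\det\begin{pmatrix}I&I\\M_i&M_j\end{pmatrix}=\det(M_j-M_i)=\pm1.$$

**Step 3: the carry in one block.** Let $i\ne j$ be in $S$, and let $y,z\in\mathbb R^e$. By (4), the congruences
$$u-u'\equiv y,\qquad M_iu-M_ju'\equiv z\pmod{\mathbb Z^e} \tag{6}$$
have a unique solution $u,u'\in[0,1)^e$, given by
$$u\equiv(M_i-M_j)^{-1}(z-M_jy),\qquad u'\equiv u-y.$$
Put $\nu_{ij}(y,z)=y-u+u'\in\mathbb Z^e$. Using a superscript $(1)$ for the first coordinate, we have
$$\nu_{ij}(y,z)^{(1)}=\lfloor y^{(1)}\rfloor+\chi_{ij}(y,z), \tag{7}$$
where the *carry* $\chi_{ij}(y,z)$ is $1$ if $u^{(1)}<\{y^{(1)}\}$ and $0$ otherwise.

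Suppose $y$ is fixed and $z$ is uniform in $[0,1)^e$. Then each of $u$ and $u'$ is uniform in $[0,1)^e$. Hence both lie in $(0,1)^e$ almost surely, and
$$\Pr\big(\chi_{ij}(y,z)=1\big)=\{y^{(1)}\}. \tag{8}$$

**Step 4: consistent carries.** Choose $x=(y_t,z_t)_t$ uniformly from the standard fundamental box of the torus. For $t\in\mathbb Z_R$, write $a_t=\lfloor y_t^{(1)}\rfloor$ and $\theta_t=\{y_t^{(1)}\}$. Let $\mathcal A$ be the event that $a_t\notin\{0,h-1\}$ for all $t\in\mathbb Z_R$. It fails with probability at most $2R/h$.

On $\mathcal A$, for each $t\in\mathbb Z_R$ and $\sigma\in\{0,1\}$, there is a unique pair of distinct elements $i_t(\sigma),j_t(\sigma)\in S$ with
$$i_t(\sigma)-j_t(\sigma)\equiv a_t+\sigma\pmod h. \tag{9}$$
Define $\Phi_t:\{0,1\}\to\{0,1\}$ by
$$\Phi_t(\sigma)=\chi_{i_{t-1}(\sigma),\,j_{t-1}(\sigma)}(y_t,z_t).$$

Condition on all the $y_t$, and suppose that $\mathcal A$ holds. Then $\Phi_t$ depends only on $z_t$, so the maps $\Phi_t$ are independent. By (8), each of $\Phi_t(0)$ and $\Phi_t(1)$ equals $1$ with probability $\theta_t$. If they differ, then one is $1$ and one is $0$. By the union bound, $\Phi_t$ is therefore nonconstant with probability at most $2\min(\theta_t,1-\theta_t)$.

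The $\theta_t$ are independent and uniform in $[0,1)$, so
$$\Pr(\mathcal A\text{ holds and no }\Phi_t\text{ is constant})\le\mathbb E\prod_{t\in\mathbb Z_R}2\min(\theta_t,1-\theta_t)=2^{-R}.$$
Consequently, with probability at least $1-\eta$, the following all hold:

- the event $\mathcal A$ occurs;
- some $\Phi_t$ is constant;
- in every block and for all $i\ne j$, the solution of (6) has $u,u'\in(0,1)^e$.

Fix such an $x$. The composition $\Phi_0\circ\Phi_{R-1}\circ\dots\circ\Phi_1$ is constant, so it has a fixed point. Thus there are $\sigma_t\in\{0,1\}$ with
$$\sigma_t=\Phi_t(\sigma_{t-1})\qquad\text{for all }t\in\mathbb Z_R. \tag{10}$$

**Step 5: the representations of $x$.** Put $i_t=i_t(\sigma_t)$ and $j_t=j_t(\sigma_t)$. The words $\mathbf i$ and $\mathbf j$ differ in every position.

For $t\in\mathbb Z_R$, let $u_t,u_t'$ solve (6) for the pair $(i_{t-1},j_{t-1})$ and the target $(y_t,z_t)$. Put $\nu_t=y_t-u_t+u'_t$. By (7), (10) and (9),
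$$\nu_t^{(1)}=a_t+\sigma_t\equiv i_t-j_t\pmod h.$$
Therefore
$$(i_t-j_t)\mathbf e_1+u_t-u_t'=y_t+(i_t-j_t)\mathbf e_1-\nu_t\equiv y_t\pmod{h\mathbb Z\times\mathbb Z^{e-1}}.$$
Together with (6), this says that the difference of the two blocks numbered $t$ in (5) is $(y_t,z_t)$ on the torus.

In block $*$, solve (6) for the pair $(i_0,j_0)$ and the target $(y_*,z_*)$. By Lemma 4, at least $\rho$ mixed pairs $(\omega,\omega')\in D_{i_0}\times D_{j_0}$ satisfy
$$\tilde\omega-\tilde\omega'\equiv\nu_{i_0j_0}(y_*,z_*)\pmod{\Gamma_*}.$$
For each of them, the patches $\pi(\mathbf i,\omega)$ and $\pi(\mathbf j,\omega')$ form a mixed complementary pair whose difference contains $x$ modulo $\Gamma$. Hence $F(x)\ge\rho$. ∎

The exceptional set can be covered at small cost.

**Proposition 6.** *For every $\varepsilon>0$ there are a torus and a coloured list of small patches, of cost at most $\kappa+\varepsilon$, such that $F\ge\rho$ everywhere.*

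*Proof.* Start with Proposition 5. Subdivide each parameter box into finitely many open boxes, discarding the walls, so that all patches become small. This preserves the cost and changes $F$ only on a null set.

The subset $E$ of the torus where $F<\rho$ is compact and has volume at most $\eta V$. We may assume it is nonempty. For a large integer $M\ge4$, it is covered by $m$ closed grid cubes $x_j+[0,1/M]^{2k}$ with $mM^{-2k}\le2\eta V$.

Put $s=\lceil\sqrt{\rho m}\rceil$. In $\mathbb R^k\times\mathbb R^k$, take the following sets:

- in colour $1$, $\rho$ copies of $x_j+\big([0,\frac1{sM}]\times[0,\frac1M]^{k-1}\big)\times\{0\}$ for each $j\in[m]$;
- in colour $2$, the set $-\frac{i}{sM}\mathbf e_1-\big(\{0\}\times[0,\frac1M]^k\big)$ for each $0\le i<s$.

The differences of colour $1$ sets and colour $2$ sets cover each of the $m$ cubes at least $\rho$ times. The total $k$-dimensional volume of the sets is
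$$(\rho m/s+s)M^{-k}\le3\sqrt{\rho m}\,M^{-k}\le3\sqrt{2\rho\eta V}.$$
Enlarge the parameter boxes slightly to open boxes. This gives small patches of total cost at most $5\sqrt{\rho\eta}$, and any two of them with different colours are complementary. After adding them, $F\ge\rho$ everywhere. Finally, choose $\eta$ so that $\eta+5\sqrt{\rho\eta}\le\varepsilon$. ∎

## 4. From the torus to every large cyclic group

**Lemma 7.** *Fix positive integers $h_1,\dots,h_d$ with product $V$, and put $n=(v/V)^{1/d}$. As $v\to\infty$, there are surjective homomorphisms $\phi:\mathbb Z^d\to\mathbb Z_v$ whose kernels have bases $b_1,\dots,b_d$ with $b_i=nh_i\mathbf e_i+o(n)$.*

*Proof.* We use Weyl's theorem [10]: the values at the positive integers of a nonconstant real polynomial with irrational leading coefficient are equidistributed modulo $1$.

*Claim.* Fix $C,\lambda>0$ and an integer $j\ge2$. If $w=(C+o(1))n^j$, then there is an integer $m=(\lambda+o(1))n$ with $\{w/m\}=o(1)$.

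To prove this, fix $\delta\in(0,1)$. Choose $\lambda'\in(\lambda,\lambda+\delta)$ with $C/(\lambda')^j$ irrational, and put $m_0=\lfloor\lambda'n\rfloor$. Since $\delta$ is arbitrary, it suffices to show that, for all large $v$, some integer $t\in[0,\delta n]$ has $\{w/(m_0+t)\}<\delta$.

Suppose this fails for infinitely many $v$. For every fixed $t$,
$$\frac{w}{m_0+t}=\sum_{i=0}^{j-1}\frac{w}{m_0^{i+1}}(-t)^i+O_t(1/n).$$
The coefficient $w/m_0^j$ tends to $C/(\lambda')^j$. Pass to a subsequence of the failing $v$ along which the other coefficients converge modulo $1$. Along it, $w/(m_0+t)\to f(t)$ modulo $1$ for each fixed integer $t\ge0$, where $f$ is a polynomial of degree $j-1$ with irrational leading coefficient. By Weyl's theorem, $\{f(t)\}\in(0,\delta)$ for some $t$. This is a contradiction, and the claim follows.

Put $w_1=v$. Suppose $i<d$ and $w_i$ is an integer with $w_i=(h_i\cdots h_d+o(1))n^{d-i+1}$. The claim gives integers $m_i,w_{i+1},c_i$ with
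$$w_i=m_iw_{i+1}+c_i,\qquad m_i=(h_i+o(1))n,\qquad c_i=o(n).$$
Then $w_{i+1}$ has the required form, so the process continues. Finally put $c_d=w_d=(h_d+o(1))n$.

Consider the surjection $\mathbb Z^d\to\mathbb Z$ with $\mathbf e_1\mapsto1$ and $\mathbf e_i\mapsto m_1\cdots m_{i-1}$. Its kernel has the basis $b_i=m_i\mathbf e_i-\mathbf e_{i+1}$ for $i<d$. It sends $b_d=(c_1,\dots,c_d)$ to $v$. Let $\phi$ be its reduction modulo $v$. ∎

The next proposition with $t=1$ proves Theorem 1 for fixed $q$ and $\rho$. Larger $t$ will give uniformity.

**Proposition 8.** *Fix $q$, $\rho$ and $\varepsilon>0$. For all sufficiently large $v$ and all integers $1\le t\le2\log v$,*
$$r_q(v,t^2\rho)\le(\kappa(q,\rho)+\varepsilon)\,t\sqrt v.$$

*Proof.* Fix a list of patches from Proposition 6 with cost at most $\kappa+\varepsilon/2$. Implied constants may depend on this list, but not on $t$.

Take $n$, $\phi$ and $b_i$ from Lemma 7, so that $n^k=\sqrt{v/V}$. Every nonzero vector of $\ker\phi$ has norm at least $(1-o(1))n$. Hence, for large $v$,
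$$\phi\text{ is injective on every set of diameter at most }n/2. \tag{11}$$

Let $B=\prod_i[0,h_i]$. There is a $\delta\in(0,1/4)$ such that every $x\in B$ has at least $\rho$ triples $(\pi,\pi',\gamma)$ counted by $F(x)$ for which $\pi-\pi'$ contains the closed ball of radius $3\delta$ about $x+\gamma$. Indeed, the points with this property form an open set, these sets increase as $\delta$ decreases, and together they cover the compact set $B$. Only finitely many $\gamma$ occur, because the patches are bounded.

**Step 1: discretization.** For each patch $\pi=(a,L,P)$ and each $\tau\in[t]$, choose $\xi_{\pi,\tau}\in\mathbb Z^d$ within distance $\delta n$ of $na$. Put
$$X_{\pi,\tau}=\xi_{\pi,\tau}+L(\mathbb Z^k\cap nP).$$
Let $X$ be the concatenation of the lists $\phi(X_{\pi,\tau})$, each with the colour of $\pi$. Since $|\mathbb Z^k\cap nP|=(\operatorname{vol}P+o(1))n^k$,
$$|X|\le(\kappa+\varepsilon/2+o(1))\,t\sqrt v. \tag{12}$$

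We claim that, for any choice of the $\xi_{\pi,\tau}$, every $g\in\mathbb Z_v$ is the difference of at least $t^2\rho$ mixed pairs of $X$.

Choose a preimage $y\in\mathbb Z^d$ of $g$ in the parallelepiped $\sum_i[0,1)b_i$. Then $y/n=x+o(1)$ for some $x\in B$, uniformly in $g$. Take one of the $\rho$ triples $(\pi,\pi',\gamma)$ above for this $x$. Write $\gamma=\sum_i s_ih_i\mathbf e_i$ with $s_i\in\mathbb Z$, and put $\gamma^*=\sum_i s_ib_i$. Then $\gamma^*\in\ker\phi$ and $\gamma^*=n\gamma+o(n)$.

For any $\tau,\tau'\in[t]$, consider the integer vector
$$w=y+\gamma^*-\xi_{\pi,\tau}+\xi_{\pi',\tau'}.$$
The point $w/n$ is within distance $2\delta+o(1)$ of $x+\gamma-a+a'$. Hence $w=Lu-L'u'$ with $u\in nP$ and $u'\in nP'$. Since $\det(L\,|\,L')=\pm1$, the vectors $u$ and $u'$ are integral. Thus
$$y+\gamma^*\in X_{\pi,\tau}-X_{\pi',\tau'}.$$
Different choices of $(\pi,\pi',\gamma,\tau,\tau')$ give different pairs of entries. This proves the claim.

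**Step 2: removing repetitions.** Choose the $\xi_{\pi,\tau}$ independently and uniformly from their allowed ranges. By (11), entries from the same $X_{\pi,\tau}$ have different values, and each $\phi(\xi_{\pi,\tau})$ is uniform on a set of $\Theta(v)$ residues. So any two entries of $X$ coincide with probability $O(1/v)$.

The expected number of coinciding pairs is therefore $O(t^2)$. Fix a choice for which the set $C$ of repeated values has size $O(t^2)$, and delete all entries with values in $C$. The remaining colour classes are disjoint sets. Every element outside
$$E=(C-X)\cup(X-C)$$
keeps all its representations.

**Step 3: repairing $E$.** Let $J=\phi\big(\mathbb Z^d\cap[-n^{1/3},n^{1/3}]^d\big)$. Then $J=-J$, and both $J$ and $J-J$ have size $O(n^{2k/3})=O(v^{1/3})$.

Cut $nP$ into $O(n^{2k/3})$ boxes whose side is a sufficiently small constant times $n^{1/3}$. This shows that each $\phi(X_{\pi,\tau})$ is covered by $O(v^{1/3})$ translates of $J$. Hence
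$$E\subseteq J-Y\qquad\text{for some }Y\subseteq\mathbb Z_v\text{ with }|Y|=O(t^3v^{1/3}).$$

Consider the two pairs of disjoint sets
$$\big(J,\ Y\setminus J\big)\qquad\text{and}\qquad\big((J-J)\setminus\{0\},\ \{0\}\big).$$
In each pair, give the first set colour $1$ and the second colour $2$. Every nonzero element $j-y$ of $E$, with $j\in J$ and $y\in Y$, is a mixed difference within one of these pairs: the first if $y\notin J$, and the second if $y\in J$. Translating both sets of a pair by the same element preserves its differences.

Add $t^2\rho$ translates of each pair, one at a time, each disjoint from all points already present. This is possible because at each stage at most
$$O(t\sqrt v)\cdot O(t^3v^{1/3})=o(v)$$
translations are forbidden. The result is a DSS of index $t^2\rho$. We added $O(t^5v^{1/3})=o(\sqrt v)$ points, so (12) completes the proof. ∎

## 5. Proof of Theorem 1

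**Case 1: $\rho\le(\log v)^2$.** Choose $q_0\ge2$ with $\sqrt{q_0/(q_0-1)}\le1+\varepsilon/4$, and put $q'=\min(q,q_0)$. A DSS on $q'$ sets is also a DSS on $q$ sets, and
$$\kappa(q',\rho)\le(1+\varepsilon/4)\,\kappa(q,\rho).$$

If $\rho\le16/\varepsilon^2$, apply Proposition 8 to $(q',\rho)$ with $t=1$. Otherwise apply it to $(q',1)$ with $t=\lceil\sqrt\rho\rceil$. In the latter case $t^2\ge\rho$ and $t\le(1+\varepsilon/4)\sqrt\rho\le2\log v$.

For a given $\varepsilon$, this uses Proposition 8 for only finitely many parameter pairs. We take its error parameter to be $\varepsilon/4$. Then, for all $v$ above a threshold depending only on $\varepsilon$,
$$r_q(v,\rho)\le(1+\varepsilon/4)^3\,\kappa(q,\rho)\sqrt v\le(1+\varepsilon)\,\kappa(q,\rho)\sqrt v.$$

**Case 2: $\rho>(\log v)^2$.** Here a routine random construction suffices, in the spirit of [4] and [9]. Put $p=(1+\varepsilon/2)\kappa/\sqrt v$, which is at most $1$ by hypothesis. Independently for each element of $\mathbb Z_v$, select it with probability $p$ and give it a uniformly random colour.

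By Markov's inequality, at most $(1+\varepsilon)\kappa\sqrt v$ elements are selected with probability at least
$$1-\frac{1+\varepsilon/2}{1+\varepsilon}\ge\frac\varepsilon4.$$

For $g\ne0$, let $Z_g$ count the $x$ such that $x$ and $x+g$ are both selected and have different colours. Then
$$\mathbb EZ_g=vp^2(1-1/q)=(1+\varepsilon/2)^2\rho,$$
which lies between $(1+\varepsilon)\rho$ and $9\rho/4$.

The graph joining each $x$ to $x+g$ has maximum degree at most $2$, so its vertices split into three independent sets. As $x$ ranges over one of these sets, the pairs $\{x,x+g\}$ are disjoint. Thus $Z_g$ is a sum of three binomial variables.

Apply the Chernoff bound $\Pr(Z\le\mathbb EZ-s)\le\exp(-s^2/(2\,\mathbb EZ))$ to each nonzero summand, with $s=\varepsilon\rho/3$. A union bound gives
$$\Pr(Z_g<\rho\text{ for some }g\ne0)\le3v\exp(-\varepsilon^2\rho/41).$$
Since $\rho>(\log v)^2$, this is less than $\varepsilon/4$ once $v$ exceeds a threshold depending only on $\varepsilon$. Hence some outcome is a DSS of index $\rho$ with redundancy at most $(1+\varepsilon)\kappa\sqrt v$. ∎

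## References

1. T. Banakh and V. Gavrylkiv, *Difference bases in cyclic groups*, arXiv:1702.02631.
2. I. Benjamini, O. Schramm and D. B. Wilson, *Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read*, Proc. 37th ACM Symposium on Theory of Computing (2005), 244–250.
3. Y. Fujiwara and V. D. Tonchev, *High-rate self-synchronizing codes*, IEEE Trans. Inf. Theory 59 (2013); arXiv:1208.5216.
4. N. Kravitz, *Generalized difference sets and autocorrelation integrals*, arXiv:2004.06611.
5. H. W. Lenstra, Jr., *Euclidean number fields of large degree*, Invent. Math. 38 (1977), 237–254.
6. V. I. Levenshtein, *One method of constructing quasilinear codes providing synchronization in the presence of errors*, Problems Inform. Transmission 7 (1971), 215–222.
7. J. G. Propp and D. B. Wilson, *Exact sampling with coupled Markov chains and applications to statistical mechanics*, Random Structures Algorithms 9 (1996), 223–252.
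8. J. Singer, *A theorem in finite projective geometry and some applications to number theory*, Trans. Amer. Math. Soc. 43 (1938), 377–385.
9. Y. Tsunoda and Y. Fujiwara, *The asymptotics of difference systems of sets for synchronization and phase detection*, arXiv:2409.10646.
10. H. Weyl, *Über die Gleichverteilung von Zahlen mod. Eins*, Math. Ann. 77 (1916), 313–352.
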